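# Superlinear gradient sampling algorithm for non-smooth functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper asks whether a non-smooth function can be minimized at a superlinear rate when it is accessible only through a black box that returns a value and one subgradient, and every call is counted. In dimension larger than one, known superlinear methods need further information about the problem or leave their inner iterations uncounted. We give a positive answer through a gradient sampling algorithm with no problem-dependent parameters. At a nondegenerate, partly smooth minimizer of a convex or subsmooth function, it reaches accuracy $\varepsilon$ after $o(\log(1/\varepsilon))$ calls. For almost every coercive linear perturbation of a locally Lipschitz semialgebraic function, it converges almost surely from any initial point to a local minimizer and needs $O(\log\log(1/\varepsilon))$ calls. We also prove that both rates are optimal under the hypotheses of our main theorem.

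## 1. Introduction

Smooth functions can be minimized superlinearly from gradient evaluations alone, for instance by Newton's method with finite differences. Whether this is possible for non-smooth functions has been asked since the 1970s; see the historical account [25]. Lewis and Wylie [22] call it "an elusive goal" of black-box non-smooth optimization. They note that the existing fast methods either exploit known structure or omit their null steps from the analysis.

Some hypothesis is necessary, since general convex functions on $\mathbb R^n$ require of the order of $n\log(1/\varepsilon)$ calls [26]. The standard one is that the function is smooth along a manifold through the minimizer and grows sharply away from it [19, 20]. The difficulty is that the black box does not reveal this manifold, or even its dimension.

Our approach starts from the gradient sampling (GS) algorithm of Burke, Lewis, and Overton [4, 15], which computes the least-norm convex combination of gradients taken near the current point. Boskos, Cortés, and Martínez [2] showed that GS does not need continuous differentiability on an open set. Their idea is that subsmoothness already controls the sampled gradients, through a first-order expansion of the subdifferential at almost every point, and that good samples only need to form a set of positive measure.

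We use the positive-measure argument for a fallback step (Lemma 3.5), and obtain our rates from an analysis at the minimizer $x_\star$. The subdifferential has no such expansion there, because it is not a singleton. We show that a similar expansion holds for the least-norm element $s$ of a suitable sample of radius $R^2$ around a point $x$, in the form
$$s=H(x-x_\star)+o(R),$$
where $H$ is the Hessian along the hidden manifold. This is accurate enough for a Newton step.

*Literature review:* Lemaréchal and Mifflin [18] obtained superlinear convergence in one dimension. In higher dimensions, the $\mathcal{VU}$-algorithm of Mifflin and Sagastizábal [24] alternates Newton steps along the manifold with cutting-plane corrections. Under suitable conditions its serious steps converge superlinearly, but the rate does not account for the calls made by its bundle subroutine. The recovery of the normal space from a bundle is studied in [7].

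Other superlinear methods use more information. The method in [1] needs a proximal operator. The bundle Newton method [22] is analyzed for finite maxima and needs Hessians and the number of active functions. Gebken and Ulbrich [12] use higher-order derivatives to obtain superlinear serious steps for subsmooth functions, with an overall rate for certain finite maxima. Charisopoulos and Davis [5] use only first-order information, but require the optimal value and sharp growth in every direction. A GS variant for finite maxima takes superlinear steps when its samples and Hessian approximations are favorable [14].

With a plain first-order oracle and all calls counted, the best general rates we know are linear or slower. They include the linear rates of cutting-plane methods for convex functions [26] and of survey descent for strongly convex finite maxima [13]; see [3, Section 3.2] for GS. For generic semialgebraic functions, Davis and Jiang [9] obtain $O(\log^3(1/\varepsilon))$ calls. Growth conditions behind such rates are studied in [16, 21]. Without structure, the complexity of approximate stationarity is polynomial in $1/\varepsilon$ [17].

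*Statement of contributions:* Our first contribution is an accelerated gradient sampling (aGS) algorithm that converges superlinearly in the total number of oracle calls (Theorem 3.4). It knows nothing about the manifold, the optimal value, or the constants of the problem. To our knowledge, it is the first such method for partly smooth functions in arbitrary dimension. Under a Hölder condition it needs $O(\log\log(1/\varepsilon))$ calls, with an explicit leading constant that is polynomial in the dimension.

The predictor–corrector pattern comes from [24]. What is new is a sampling routine of bounded cost that supplies everything this pattern needs, together with a certified search for the unknown scale.

Our second contribution shows that the theorem covers subsmooth functions under partial smoothness and the usual nondegeneracy conditions, with no smoothness off the manifold. It also covers generic definable functions, by stratification arguments that follow [8, 9, 11].

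Our final contribution is a pair of matching lower bounds, valid for randomized algorithms, obtained by adapting the bisection argument of [26].

Section 2 collects the background. Section 3 describes and analyzes the algorithm, Section 4 verifies its hypotheses, and Section 5 gives the lower bounds. The more technical proofs are in the Appendix.

## 2. Preliminaries and tools from non-smooth analysis

We write $\|\cdot\|$ for the Euclidean and operator norms, $B(x,r)$ for closed balls, and $e_1,\dots,e_n$ for the standard basis. The pseudoinverse of a matrix $A$ is $A^\dagger$.

*Non-smooth analysis:* Let $f$ be locally Lipschitz. Its Clarke generalized gradient $\bar\partial f(x)$ is the convex hull of the limits of gradients along sequences tending to $x$ in any fixed full-measure set of differentiability points [6]. The Goldstein subdifferential is $\bar\partial_rf(x):=\operatorname{conv}\bar\partial f(B(x,r))$. The function is *subsmooth*, or lower-$\mathcal C^2$, if it is locally the maximum of a compactly parameterized family of $\mathcal C^2$ functions whose derivatives up to order two are jointly continuous.

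**Proposition 2.1 (Subgradient inequality [27, Theorem 10.33]).** *If $f$ is subsmooth near $x_\star$, there is $\kappa\ge0$ such that $f+\kappa\|\cdot\|^2$ is convex near $x_\star$. Hence, for $x,x'$ near $x_\star$ and $v\in\bar\partial f(x)$,*
$$f(x')\ge f(x)+\langle v,x'-x\rangle-\kappa\|x'-x\|^2.\tag{2.1}$$

*Manifolds:* Let $\mathcal M\ni x_\star$ be a $\mathcal C^2$ submanifold of $\mathbb R^n$ on which $f$ is $\mathcal C^2$. Dimensions $0$ and $n$ are allowed. For $y\in\mathcal M$, let $P_y$ be the orthogonal projector onto the tangent space, $Q_y:=I-P_y$ the projector onto the normal space $\mathcal N_y$, and $\nabla_{\mathcal M}f(y)$ the gradient of $f|_{\mathcal M}$. We abbreviate $P_\star:=P_{x_\star}$ and $Q_\star:=Q_{x_\star}$.

Let $\pi(x)$ be the point of $\mathcal M$ nearest to $x$, and $d(x):=\|x-\pi(x)\|$. Near $x_\star$, the maps $\pi$, $y\mapsto P_y$, and $\nabla_{\mathcal M}f$ are well defined and Lipschitz. For $y,y'\in\mathcal M$ near $x_\star$ and small $w$,
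$$\|Q_y(y'-y)\|=O(\|y'-y\|^2),\qquad d(y+w)\le\|Q_yw\|+O(\|w\|^2),\tag{2.2}$$
$$f(y')=f(y)+\langle\nabla_{\mathcal M}f(y),y'-y\rangle+O(\|y'-y\|^2).\tag{2.3}$$

**Definition 2.2 (Partial smoothness [20]).** A subsmooth function $f$ is *partly smooth* at $x_\star$ relative to such a manifold $\mathcal M$ if the affine hull of $\bar\partial f(x_\star)$ is a translate of $\mathcal N_{x_\star}$, and the restriction of $\bar\partial f$ to $\mathcal M$ is continuous at $x_\star$.

*Definable sets:* "Definable" refers to an o-minimal structure on the real field, such as the semialgebraic sets. We use the standard facts about dimension from [10], and the following result.

**Theorem 2.3 (Verdier stratifications [23]).** *Every definable set has a finite partition into definable $\mathcal C^2$ manifolds with the following property. Let $S,S'$ be two of them, and let $a\in S$ and $a'\in S'$ tend to a point of $S\cap\operatorname{cl}S'$. Then every unit vector tangent to $S$ at $a$ is within $O(\|a-a'\|)$ of the tangent space of $S'$ at $a'$, and $a-a'$ is within $o(\|a-a'\|)$ of that space.*

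## 3. Superlinear gradient sampling algorithm

### 3.1. Objective function class

**Assumption 3.1 (Objective and oracle).** The function $f:\mathbb R^n\to\mathbb R$ is locally Lipschitz and has bounded sublevel sets. A call at $x$ returns $f(x)$ and $g(x)\in\bar\partial f(x)$, where $g$ is Borel and equals $\nabla f$ almost everywhere.

The last equality is automatic for subsmooth and for definable functions, since $\bar\partial f$ is then a singleton almost everywhere.

**Definition 3.2 (Nondegenerate minimizer).** Let $\mathcal M\ni x_\star$ be as in Section 2. Suppose that $\nabla_{\mathcal M}f(x_\star)=0$ and that the Hessian of $f|_{\mathcal M}$ at $x_\star$ is positive definite. Let $H$ be this Hessian, extended by zero on $\mathcal N_{x_\star}$.

We call $x_\star$ a *nondegenerate minimizer* if there are $c>0$ and a nondecreasing function $\omega\ge0$ with $\omega(0^+)=0$ such that the following hold for all $x$ near $x_\star$ and $v\in\bar\partial f(x)$. Here $y:=\pi(x)$ and $\omega_x:=\omega(\|x-x_\star\|)$.

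- (N1) $f(x)\ge f(y)+c\,d(x)$;
- (N2) $|f(x)+\langle v,y-x\rangle-f(y)|\le\omega_x\,d(x)$;
- (N3) $\|P_yv-\nabla_{\mathcal M}f(y)\|\le\omega_x\sqrt{d(x)}$;
- (N4) $\|\nabla_{\mathcal M}f(y)-H(y-x_\star)\|\le\omega_x\|x-x_\star\|$.

It is *$\alpha$-Hölder*, for $\alpha\in(0,1/2]$, if we can take $\omega(t)=O(t^\alpha)$.

Condition (N4) always holds for some $\omega$, and is listed only to name the modulus. Conditions (N2) and (N3) are versions of the $(b)$- and strong $(a)$-regularity of [8], with (N3) weaker than the latter. A model case is $f(x)=|x_2-x_1^2|+2x_1^2$, where $\mathcal M$ is a parabola.

We fix a Lipschitz constant $L\ge c$ of $f$ near $x_\star$ and set $\chi:=L/c$.

### 3.2. Accelerated gradient sampling algorithm

We call a point $x$ *$r$-certified* if $\operatorname{dist}(0,\bar\partial_{2r^2}f(x))\le r$. The algorithm produces certified points with rapidly decreasing $r$, using two routines.

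---

**Sampling routine $\mathcal S(x,R,m)$**

(a) Start a run at each of the $2n$ points $z^0=x\pm R^2e_i$. A run calls the oracle at $z^t$ and sets
$$z^{t+1}:=z^t-\frac{R^2}{m}\frac{g(z^t)}{\|g(z^t)\|}.$$
It ends after $m^2$ calls, or earlier if $g(z^t)=0$ or $z^{t+1}\notin B(x,2R^2)$. Let $Z$ be the set of all queried points.

(b) Return:

- the least-norm element $s$ of $\operatorname{conv}g(Z)$;
- the matrix $\Pi$ whose $i$th column is the projection of $e_i$ onto $W:=\{p\mid\langle g(z),p\rangle\le R\text{ for all }z\in Z\}$;
- the minimizer $x^+$ of $\max_{z\in Z}\{f(z)+\langle g(z),\cdot-z\rangle\}$ over $B(x,R^2)$ that is closest to $x$.

**Newton trial at $(x,r)$ with parameters $(K,m)$**

(a) Set $R:=Kr$. Obtain $s_0$ and $\Pi$ from $\mathcal S(x,R,m)$, and $s_i$ from $\mathcal S(x+r\Pi e_i,R,m)$ for $i=1,\dots,n$.

(b) Set $A:=I-\Pi+r^{-1}[s_1-s_0,\dots,s_n-s_0]$ and $x':=x-\Pi A^\dagger s_0$.

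(c) Obtain $x^+$ from $\mathcal S(x',R,m)$. Set $\hat x:=x^+$ if $f(x^+)\le f(x)$ and $\|x^+-x\|\le\sqrt r$. Otherwise set $\hat x:=x$.

(d) Obtain $\hat s$ from $\mathcal S(\hat x,r/K,m)$. The trial *succeeds*, with output $(\hat x,r/K)$, if $\|\hat s\|\le r/K$.

---

A trial makes at most $2nm^2(n+3)+1\le9n^2m^2$ calls. For an integer $b\ge1$, let $\nu(b)$ be one plus the exponent of $2$ in the factorization of $b$.

---

**Accelerated Gradient Sampling Algorithm**

**Step 0: (Initialization)** Choose $x^0\in\mathbb R^n$. Set $r_0:=1$, $T:=1$, $b:=0$, and $k:=0$.

**Step 1: (Exploration)** Draw $\xi^k$ uniformly from $B(x^k,1)$. If $f(\xi^k)\le f(x^k)-r_k$, set $z:=\xi^k$ and go to Step 4.

**Step 2: (Bold trials)** For $m=1,\dots,T$, run the trial at $(x^k,r_k)$ with $K=2r_k^{-1/m}$. At the first success, let $(x^{k+1},r_{k+1})$ be its output and go to Step 5.

**Step 3: (Cautious trials)** Set $b:=b+1$. For $m=T,\dots,1$, run the trial at $(x^k,r_k)$ with $K=2^{2^m}$. At the first success, let $(x^{k+1},r_{k+1})$ be its output, set $T:=m+\nu(b)$, and go to Step 5. If none succeeds, set $T:=\nu(b)$ and $z:=x^k$.

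**Step 4: (Plain gradient sampling)** Set $r:=r_k/2$ and repeat the following round.

(i) Call the oracle at $n+1$ independent uniform points of $B(z,2r^2)$. Let $v$ be the least-norm convex combination of the returned subgradients.

(ii) If $\|v\|\le r$, set $(x^{k+1},r_{k+1}):=(z,r)$ and go to Step 5.

(iii) If $f(z-r^2v/\|v\|)\le f(z)-r^3/2$, replace $z$ by $z-r^2v/\|v\|$.

**Step 5: (Update)** Increase $k$ by one and return to Step 1.

---

The runs of the sampling routine fall onto the hidden manifold from all sides, so their subgradients positively span its normal space. As a result, $s$ approximates the gradient along the manifold, $\Pi$ approximates the tangent projector, and $x^+$ lies almost on the manifold.

A trial takes a Newton step, corrects it, and tries to certify an improvement by the factor $K$. It may fail because $K$ is too small for the unknown constants, because $K$ is too large for the unknown modulus $\omega$, or because $m$ is too small. Steps 2 and 3 search for suitable values. The increments $\nu(b)$ are unbounded but have bounded averages, so the budget $T$ becomes large enough at little cost.

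By construction, $f(x^k)$ is nonincreasing, $r_{k+1}\le r_k/2$, and $x^k$ is $r_k$-certified for $k\ge1$.

**Remark 3.3 (Role of exploration).** Step 1 is a plain random search, whose only purpose is to exclude limits that are not local minimizers. Without it, accumulation points are still Clarke stationary, by the certificates and the outer semicontinuity of $\bar\partial f$. Parts (ii) and (iii) below then hold with the same proofs. The step can therefore be dropped for convex $f$. •

### 3.3. Convergence of the aGS algorithm

If $x^k\to x_\star$, let $N(\varepsilon)$ be the total number of calls made, in all steps and routines, until the iterates enter $B(x_\star,\varepsilon)$ for good.

**Theorem 3.4 (Superlinear convergence of the aGS algorithm).** *Let Assumption 3.1 hold and let $x^0$ be arbitrary. With probability one:*

*(i) Every iteration is finite, $\{x^k\}$ is bounded, and all its accumulation points are local minimizers of $f$.*

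*(ii) If an accumulation point $x_\star$ is a nondegenerate minimizer, then $x^k\to x_\star$ and*
$$N(\varepsilon)=o(\log(1/\varepsilon)).$$

*(iii) If $x_\star$ is also $\alpha$-Hölder, then, with $m_\star:=\lceil\max\{8\sqrt n\chi,6/\alpha\}\rceil$,*
$$N(\varepsilon)\le10n^2m_\star^4\log_2\log_2(1/\varepsilon)+O(1).$$

The asymptotic terms refer to $\varepsilon\to0$ and depend on $f$ and on the run. Part (ii) is R-superlinear convergence: the $N$th root of the error after $N$ calls tends to zero.

The proof uses four auxiliary results. The first is a simple form of the positive-measure argument of [2].

**Lemma 3.5 (Finiteness of Step 4).** *Each execution of Step 4 ends with probability one.*

In the other three, $x_\star$ is a nondegenerate minimizer and
$$\operatorname{err}(x):=\|x-x_\star\|+\sqrt{d(x)},\qquad\eta(R):=\omega(2R)+\sqrt R.$$
Their constants, including those in $O(\cdot)$, do not depend on $x$, $r$, $R$, $K$, or $m$.

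**Lemma 3.6 (Error bounds).** *There are $C_0\ge1$ and $\delta,\bar r>0$ such that, for $x\in B(x_\star,2\delta)$:*

*(i) $C_0^{-1}\operatorname{err}(x)^2\le f(x)-f(x_\star)\le C_0\operatorname{err}(x)^2$;*

*(ii) if $x$ is $r$-certified and $r\le\bar r$, then $\operatorname{err}(x)\le C_0r$.*

**Proposition 3.7 (Accuracy of the sampling routine).** *There are $\theta,\bar R\in(0,1)$ with the following property. If $R\le\bar R$, $\operatorname{err}(x)\le\theta R$, and $m\ge8\sqrt n\chi$, then the output of $\mathcal S(x,R,m)$ satisfies*

*(i) $s=H(x-x_\star)+O(\eta(R)R)$ and $\|s\|\le R$;*

*(ii) $\Pi=P_\star+O(\eta(R))$ and $\|Q_{\pi(x)}\Pi\|=O(R)$;*

*(iii) $d(x^+)=O(\eta(R)R^2)$.*

The three results above are proved in the Appendix. They give a range of parameters for which trials must succeed.

**Proposition 3.8 (Successful trials).** *There are $K_0\ge2$ and $\eta_0\in(0,1)$ such that the trial at $(x,r)$ with parameters $(K,m)$ succeeds whenever*
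$$\operatorname{err}(x)\le C_0r,\qquad m\ge8\sqrt n\chi,\qquad K\ge K_0,\qquad K^4\eta(Kr)\le\eta_0.$$

*Proof.* Write $R=Kr$ and $\eta=\eta(R)$. Since $r\le R\le\eta^2\le\eta_0^2$, all scales are small when $\eta_0$ is small. For $K_0\ge C_0/\theta$, Proposition 3.7 applies at $x$.

Consider a vector $u=O(r)$. Applying (2.2) with $y=\pi(x)$ and $w=x-y+\Pi u$, and using Proposition 3.7(ii), we get $d(x+\Pi u)=O(rR)$. Thus
$$\operatorname{err}(x+\Pi u)=O(\sqrt{rR})=O(R/\sqrt K).\tag{3.1}$$
For large $K_0$, Proposition 3.7 therefore applies at each $x+r\Pi e_i$. It gives $(s_i-s_0)/r=H\Pi e_i+O(K\eta)$, so
$$A=A_\star+O(K\eta),\qquad A_\star:=Q_\star+H.$$
The matrix $A_\star$ is invertible and $A_\star^{-1}H=P_\star$. Since $K\eta\le\eta_0$, for small $\eta_0$ the matrix $A$ is invertible and
$$A^{-1}s_0=P_\star(x-x_\star)+O(\eta R)=O(r).$$
The last constant does not depend on $K$. By (3.1), after enlarging $K_0$ once more, Proposition 3.7 also applies at $x'$.

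By (2.2), $Q_\star(x-x_\star)=O(r^2)$, and hence
$$x'-x_\star=Q_\star(x-x_\star)+O(\eta R)=O(\eta R).$$
Now $\|x^+-x'\|\le R^2$ and Proposition 3.7(iii) yield
$$\operatorname{err}(x^+)=O(\sqrt\eta\,R)=O(\sqrt{\eta_0}\,r/K).$$
In particular, $\|x^+-x\|=O(r)$, which is at most $\sqrt r$ for small $\eta_0$. So $f(\hat x)\le f(x^+)$ in both cases of part (c) of the trial.

Lemma 3.6(i) then gives $\operatorname{err}(\hat x)\le C_0\operatorname{err}(x^+)\le\theta r/K$ for small $\eta_0$. Proposition 3.7(i), at scale $r/K$, shows that $\|\hat s\|\le r/K$. ∎

*Proof of Theorem 3.4.*

*Step 1: Accumulation points are local minimizers.* Iterations are finite by Lemma 3.5. The iterates stay in a sublevel set, so they are bounded, and $f(x^k)$ decreases to a limit $f_\infty$.

As in [2], we use a countable family of events. Let $U$ be a ball with rational center and positive rational radius. By the conditional Borel–Cantelli lemma, almost surely, if $U\subset B(x^k,1)$ infinitely often, then $\xi^k\in U$ infinitely often. Fix a run for which this holds for all such $U$.

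If an accumulation point $\bar x$ is not a local minimizer, some such $U\subset B(\bar x,1/2)$ satisfies $\max_Uf<f(\bar x)=f_\infty$. Since $r_k\to0$, exploration eventually accepts a point of $U$. This gives $f(x^{k+1})<f_\infty$, a contradiction.

*Step 2: The iterates remain near $x_\star$.* Let $x_\star$ be a nondegenerate accumulation point, so that $f_\infty=f(x_\star)$. Suppose that $k$ is large and $x^k\in B(x_\star,\delta)$. Lemma 3.6 gives $f(x^k)-f_\infty\le C_0^3r_k^2<r_k$, so the exploration point is not accepted.

Every other move in iteration $k$ has length at most $\sqrt{r_k}\le\delta$ and does not increase $f$. On $B(x_\star,2\delta)\setminus B(x_\star,\delta)$ we have $f\ge f_\infty+\delta^2/C_0>f(x^k)$. Hence $x^{k+1}\in B(x_\star,\delta)$. By induction, for all large $k$, exploration is not accepted and
$$\operatorname{err}(x^k)\le C_0r_k.\tag{3.2}$$

*Step 3: Proof of (ii).* Set $\ell_k:=\log_2(1/r_k)\ge k$, and let $T_k$ be the budget at the start of iteration $k$. A successful cautious trial increases $\ell$ by $2^m$, and $\nu(b)\le1+\log_2b$. Therefore
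$$T_k\le1+2\log_2\ell_k\qquad(k\ge1).\tag{3.3}$$
An iteration that avoids plain gradient sampling makes at most $19n^2T_k^3$ calls.

If iteration $i$ ends with a bold trial, then $\ell_{i+1}-\ell_i\ge\ell_i/T_i$. By (3.3), its cost is both $o(\ell_{i+1}-\ell_i)$ and $o(\ell_i)$. So the iterations $i\le k$ of this kind cost $o(\ell_k)$ in total.

Next, let $k_1<k_2<\cdots$ be the iterations that reach the cautious trials. If there are finitely many, they cost $O(1)$. Otherwise, let $m_b$ be the successful index in iteration $k_b$, with $m_b:=0$ if there is none. Then $T_{k_{b+1}}=m_b+\nu(b)$.

We claim that $m_b\to\infty$. Fix any integer $\bar m\ge8\sqrt n\chi$ with $2^{2^{\bar m}}\ge K_0$. By (3.2) and Proposition 3.8, for large $k$ the cautious trial with index $\bar m$ succeeds whenever it is run. Since $\nu$ is unbounded, $T_{k_b}\ge\bar m$ for arbitrarily large $b$. The cautious trials are run in decreasing order, so for such a large $b$ we get $m_b\ge\bar m$, and thus $T_{k_{b+1}}\ge\bar m$. By induction, $m_b\ge\bar m$ from then on, which proves the claim.

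In particular, plain gradient sampling is executed finitely often. Moreover,
$$\sum_{b<J}\nu(b)^3\le J\sum_{j\ge1}j^32^{1-j}=O(J).$$
The iterations $k_1,\dots,k_J$ therefore cost at most
$$O(1)+19n^2\sum_{b<J}(m_b+\nu(b))^3=O\Big(J+\sum_{b<J}m_b^3\Big)=o\Big(\sum_{b<J}2^{m_b}\Big)=o(\ell_{k_J}).$$

Altogether, iterations $0,\dots,k$ cost $o(\ell_k)$. Let $k$ be the last index with $C_0r_k>\varepsilon$. Then $\ell_k<\log_2(C_0/\varepsilon)$, and for small $\varepsilon$ all later iterates lie in $B(x_\star,\varepsilon)$ by (3.2). This proves (ii).

*Step 4: Proof of (iii).* Here $\eta(R)=O(R^\alpha)$. For $K=2r_k^{-1/m_\star}$, we have $K\to\infty$ and
$$K^4\eta(Kr_k)=O\big(r_k^{\alpha-5/m_\star}\big)\to0.$$
So for large $k$, the bold trial with index $m_\star$ succeeds whenever it is run.

If the cautious trials were reached infinitely often, they would be reached at arbitrarily late iterations with $T_k\ge m_\star$, because $\nu$ is unbounded. This is impossible. Hence every late iteration ends with a bold trial of index $m\le m_\star$. It makes at most $10n^2m_\star^3$ calls and gives $\ell_{k+1}\ge(1+1/m_\star)\ell_k$. Thus $\ell_k$ at least doubles every $m_\star$ iterations, and (iii) follows from (3.2). ∎

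## 4. Guarantees for subsmooth and for generic functions

We verify Definition 3.2 in two settings. Both propositions are proved in the Appendix. The first uses subsmoothness in place of any differentiability off the manifold.

**Proposition 4.1 (Subsmooth functions).** *Let $f$ be subsmooth near $x_\star$ and partly smooth there relative to $\mathcal M$. Suppose that $0$ is in the relative interior of $\bar\partial f(x_\star)$, and that $f(y)\ge f(x_\star)+\mu\|y-x_\star\|^2$ for some $\mu>0$ and all $y\in\mathcal M$ near $x_\star$. Then $x_\star$ is a nondegenerate minimizer.*

A convex function with a strict local minimizer has bounded sublevel sets and no other local minimizer. Theorem 3.4 therefore gives the following.

**Corollary 4.2 (Convex functions).** *Let $f:\mathbb R^n\to\mathbb R$ be convex and satisfy the hypotheses of Proposition 4.1. For every Borel subgradient oracle and every $x^0$, almost surely $x^k\to x_\star$ and $N(\varepsilon)=o(\log(1/\varepsilon))$.*

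**Remark 4.3 (Maximum eigenvalues and finite maxima).** By (A.4) below, the minimizer in Proposition 4.1 is $\frac12$-Hölder if $\mathcal M$ and $f|_{\mathcal M}$ are $\mathcal C^3$ and the left side of (N2) is $O(d(x)^2)$.

The last condition holds when $f$ is the largest eigenvalue of a $\mathcal C^3$ symmetric matrix function $F$, with constant multiplicity along $\mathcal M$. Indeed, subgradients at $x$ are convex combinations of gradients of the functions $q^\top F(\cdot)q$, where $q$ is a unit top eigenvector of $F(x)$. By the spectral gap, $q$ is within $O(d(x))$ of the top eigenspace of $F(y)$, so $q^\top F(y)q=f(y)+O(d(x)^2)$. Finite maxima correspond to diagonal $F$. •

The second setting needs no subsmoothness. Write $f_p:=f-\langle p,\cdot\rangle$.

**Proposition 4.4 (Generic definable functions).** *Let $f:\mathbb R^n\to\mathbb R$ be locally Lipschitz and definable. For almost every $p$, every local minimizer of $f_p$ is nondegenerate. If $f$ is semialgebraic, each of them is also $\alpha$-Hölder for some $\alpha$.*

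Combining this with all three parts of Theorem 3.4 removes every hypothesis on the limit point.

**Corollary 4.5 (Generic superlinear convergence).** *Let $f$ be as in Proposition 4.4. For almost every $p$ such that $f_p$ has bounded sublevel sets, and for every $x^0$, the aGS algorithm applied to $f_p$ converges almost surely to a local minimizer with $N(\varepsilon)=o(\log(1/\varepsilon))$. If $f$ is semialgebraic, then $N(\varepsilon)=O(\log\log(1/\varepsilon))$.*

## 5. Optimality of the rates

The minimizer of a strongly convex $\mathcal C^2$ function on $\mathbb R$ is nondegenerate, with $\mathcal M=\mathbb R$. It is Hölder if $f''$ is Lipschitz. The next result thus shows that no particular superlinear rate can be promised in Theorem 3.4(ii), and that the order $\log\log(1/\varepsilon)$ in part (iii) is optimal.

**Proposition 5.1 (Lower bounds).** *Consider any deterministic or randomized algorithm that queries $(f,f')$ on $\mathbb R$. Let $\Delta_N$ be the distance from the minimizer of $f$ to the nearest of its first $N$ queries.*

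*(i) If $\varepsilon_N>0$ and $\varepsilon_N^{1/N}\to0$, there is a strongly convex $\mathcal C^2$ function for which, almost surely, $\Delta_N\ge\varepsilon_N$ for all large $N$.*

*(ii) There is a strongly convex function with Lipschitz $f''$ for which, almost surely, $\Delta_N\ge2^{-8^N}$ for all large $N$.*

*Proof.* Fix a smooth $\psi$, supported in $(-1,1)$, with $\psi(t)=-t$ on $[-\frac12,\frac12]$. Fix $a\in(0,\frac14]$ with $a\max|\psi''|\le\frac12$. Given $a_j\in(0,a]$ tending to zero and independent uniform signs $\sigma_j$, define
$$u_1=0,\qquad\lambda_1=1,\qquad u_{j+1}=u_j+\sigma_ja_j\lambda_j,\qquad\lambda_{j+1}=a_j\lambda_j/2,$$
$$f(x):=\frac{x^2}2+\sum_{j\ge1}\sigma_ja_j\lambda_j^2\,\psi\Big(\frac{x-u_j}{\lambda_j}\Big).$$

Let $I_j:=[u_j-\lambda_j,u_j+\lambda_j]$. The two possible intervals $I_{j+1}$ are disjoint and lie in the interior of the middle half of $I_j$, where the $j$th term is affine. So the second derivatives of the terms have disjoint supports, and $f$ is $\mathcal C^2$ with $f''\ge\frac12$. On $I_j$ we have $f'(x)=x-u_j+O(\lambda_j)$. Hence the minimizer is the common point of the $I_j$.

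Let $J_N$ be the largest $j$ such that $I_j$ contains one of the first $N$ queries, or zero if there is none. Condition on the random seed of the algorithm. The event $\{J_N=j\}$, and the answers received on it, depend only on $\sigma_1,\dots,\sigma_j$. Given these signs, the next query lies in $I_{j+1+i}$ with probability at most $2^{-i}$.

The increments of $J_N$ are therefore conditionally dominated by geometric variables of mean two. Almost surely, for all large $N$,
$$J_N+1\le5N/2\qquad\text{and}\qquad\Delta_N\ge\lambda_{J_N+1}/2.$$
By Fubini's theorem, some fixed sign sequence has this property for almost every seed.

For (i), take $a_j:=\min\{a,\sup_{N\ge j/3}\varepsilon_N^{1/(4N)}\}$. For large $N$, this gives $\Delta_N\ge\lambda_{3N}/2\ge8^{-N}\varepsilon_N^{3/4}\ge\varepsilon_N$.

For (ii), take $a_j:=a\lambda_j$. The third derivatives of the terms are then uniformly bounded, so $f''$ is Lipschitz. Also $\log_2(1/\lambda_j)=O(2^j)$, and the bound follows since $2^{5/2}<8$. ∎

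## 6. Conclusions

Values and subgradients suffice for superlinear convergence at nondegenerate non-smooth minimizers, with every oracle call counted. The result covers partly smooth convex and subsmooth functions, as well as generic definable ones.

Our guarantees are asymptotic and assume an exact oracle and exact arithmetic. We do not bound the initial phase, and we make no claim about practical performance. Natural next questions are whether samples can be reused across trials, as in quasi-Newton methods, and whether the rates persist under the inexact inner maximization considered in [2].

## Appendix

### A.1. Proofs from Section 3

*Proof of Lemma 3.5.* Each move lowers $f$ by at least $r^3/2$, so there are finitely many moves. Between moves, the rounds are independent and identically distributed. It suffices to show that, at a fixed $z$, a round stops or moves with positive probability.

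Let $E$ be the compact support of the law of $g$ at a uniform point of $B(z,2r^2)$. Let $G:=\operatorname{conv}E$, and let $v_\star$ be the least-norm element of $G$. By Carathéodory's theorem, $v_\star$ is a convex combination of $n+1$ points of $E$. For each $\beta>0$, with positive probability the sampled subgradients belong to $E$ and are within $\beta$ of these points. On that event,
$$v\in G,\qquad\|v\|\le\|v_\star\|+\beta,\qquad\|v-v_\star\|^2\le\|v\|^2-\|v_\star\|^2.$$

If $\|v_\star\|<r$, the round stops for small $\beta$. Otherwise, since $\langle w,v_\star\rangle\ge\|v_\star\|^2$ on $G$, for small $\beta$ we have $\langle w,v/\|v\|\rangle\ge r/2$ for all $w\in G$. As $\nabla f\in E$ almost everywhere in the ball, $\bar\partial f\subset G$ in its interior. Lebourg's mean value theorem [6, Theorem 2.3.7] then gives the decrease required for a move. ∎

*Proof of Lemma 3.6.* Let $y=\pi(x)$. The difference $f(x)-f(y)$ lies between $c\,d(x)$ and $L\,d(x)$, and $f(y)-f(x_\star)$ is comparable to $\|y-x_\star\|^2$. Since $\|x-x_\star\|$ and $\|y-x_\star\|$ differ by at most $d(x)$, part (i) follows.

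For (ii), take $\delta$ and $\bar r\le c/4$ so small that $\omega\le c/2$ at all points involved. For $z\in B(x,2r^2)$ and $v\in\bar\partial f(z)$, conditions (N1) and (N2) give $\langle v,z-\pi(z)\rangle\ge\frac c2d(z)$. As $\pi$ is Lipschitz,
$$\langle v,x-y\rangle\ge\tfrac c2d(x)-O(r^2).$$
This passes to convex combinations, and thus to an element $\bar v\in\bar\partial_{2r^2}f(x)$ with $\|\bar v\|\le r\le c/4$. Hence $d(x)=O(r^2)$.

Condition (N3) at the points $z$ now gives $\|P_y\bar v-\nabla_{\mathcal M}f(y)\|=O(r)$, so $\nabla_{\mathcal M}f(y)=O(r)$. For small $\delta$, (N4), (2.2), and positive definiteness give $\|y-x_\star\|=O(\|\nabla_{\mathcal M}f(y)\|)$. Therefore $\operatorname{err}(x)=O(r)$. ∎

*Proof of Proposition 3.7.* Set $a:=1/(4\sqrt n)$ and $\theta:=\min\{a,(1+2\|H\|)^{-1}\}$. Write $y=\pi(x)$, $P=P_y$, $Q=Q_y$, and $\eta=\eta(R)$. We shrink $\bar R$ as needed, independently of $m$.

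*Step 1: Individual subgradients.* Let $z\in B(x,2R^2)$, $v\in\bar\partial f(z)$, and $y'=\pi(z)$. Then $\|z-x_\star\|\le2R$, $d(z)\le3R^2$, and $\|y'-y\|\le6R^2$. Conditions (N3) and (N4) at $z$, together with $\|H\|\theta\le\frac12$, give
$$Pv=H(x-x_\star)+O(\eta R),\qquad\|Pv\|\le R.\tag{A.1}$$
By (A.1), (2.2), and (2.3), both $\langle v,y'-y\rangle$ and $f(y')-f(y)$ are $O(R^3)$. So (N2) gives
$$f(z)+\langle v,y-z\rangle=f(y)+O(\eta R^2).\tag{A.2}$$
Finally, $z-y'=Q_{y'}(z-y')=Q(z-y)+O(R^4)$. Combining this with (N1) and (N2), we obtain
$$\langle v,Q(z-y)\rangle\ge c\|Q(z-y)\|-O(\eta R^2).\tag{A.3}$$

*Step 2: The sample positively spans the normal space.* We claim that, with $c_1:=ac/(5\chi)$,
$$\max_{z\in Z}\langle g(z),u\rangle\ge c_1\|u\|\qquad\text{for all }u\in\mathcal N_y.\tag{$*$}$$
Let $u\in\mathcal N_y$ be a unit vector. Choose an index and a sign with $\langle\pm e_i,u\rangle\ge4a$, and consider the corresponding run. Put $w^t:=(z^t-y)/R^2$ and $v^t:=g(z^t)$. Since $d(x)\le aR^2$, we have $\langle w^0,u\rangle\ge3a$ and $\|w^0\|\le5/4$.

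Suppose that $z^t\in B(x,2R^2)$ and $\|Qw^t\|\ge a$. By (A.3), $\langle v^t,Qw^t\rangle\ge\frac c2\|Qw^t\|$, so $c/2\le\|v^t\|\le L$. Using $m\ge2\chi/a$, we get
$$\|Qw^{t+1}\|^2\le\|Qw^t\|^2-\frac{\|Qw^t\|}{\chi m}+\frac1{m^2}\le\Big(\|Qw^t\|-\frac1{4\chi m}\Big)^2.$$
Starting from $t=0$, there can therefore be at most $5\chi m\le m^2$ consecutive steps of this kind.

By (A.1), these steps change $Pw^t$ by at most $10\chi R/c\le\frac12$ in total. Since $\|Qw^t\|$ decreases, we have $\|w^t\|\le7/4$, and so $z^t$ stays in $B(x,2R^2)$. Thus the run is not interrupted before it reaches an index $\tau\le5\chi m$ with $\|Qw^\tau\|<a$. Then
$$\frac1m\sum_{t<\tau}\frac{\langle v^t,u\rangle}{\|v^t\|}=\langle w^0-w^\tau,u\rangle\ge2a.$$
Some summand is at least $2a/(5\chi)$. As $\|v^t\|\ge c/2$, this proves $(*)$.

*Step 3: The least-norm element.* By $(*)$, some $v\in g(Z)$ satisfies $\langle v,Qs\rangle\le-c_1\|Qs\|$. The estimates (A.1) hold for $s$ by convexity, and the minimality of $s$ gives
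$$0\le\langle s,v\rangle\le R^2-c_1\|Qs\|.$$
So $Qs=O(R^2)$, and $s=H(x-x_\star)+O(\eta R)$. In particular, $\|s\|\le R/2+O(\eta R)\le R$. This proves (i).

*Step 4: The tangent projector.* Let $p_i:=\Pi e_i$. Since $0\in W$, we have $\|p_i\|\le1$. By $(*)$ and (A.1), some $v\in g(Z)$ satisfies
$$c_1\|Qp_i\|\le\langle v,p_i\rangle-\langle Pv,p_i\rangle\le2R.$$
Also $Pe_i\in W$ by (A.1), so $\langle e_i-p_i,Pe_i-p_i\rangle\le0$. This rearranges to
$$\|Pe_i-p_i\|^2\le\langle Qe_i,p_i\rangle\le2R/c_1.$$
Since $P=P_\star+O(R)$ and $\eta\ge\sqrt R$, part (ii) follows.

*Step 5: The correction.* The point $y$ lies in $B(x,R^2)$. By (A.2) and the minimality of $x^+$, we have $\langle g(z),x^+-y\rangle\le O(\eta R^2)$ for all $z\in Z$. The tangential part of this product is at most $2R^3$ in absolute value, by (A.1). So $(*)$ gives $\|Q(x^+-y)\|=O(\eta R^2)$, and (2.2) gives (iii). ∎

### A.2. Proofs from Section 4

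*Proof of Proposition 4.1.* Quadratic growth gives $\nabla_{\mathcal M}f(x_\star)=0$ and a positive definite Hessian, so it remains to check (N1)–(N3). Write $y=\pi(x)$ and $d=d(x)$.

The map $\bar\partial f$ is locally bounded, outer semicontinuous, and continuous along $\mathcal M$ at $x_\star$. Hence there is $\beta(x)$, tending to zero as $x\to x_\star$, such that
$$\bar\partial f(x)\cup\bar\partial f(x_\star)\subset\bar\partial f(y)+B(0,\beta(x)).$$
By (2.1) at $y$, every $v$ in the set on the left satisfies
$$f(x)\ge f(y)+\langle v,x-y\rangle-\beta(x)d-\kappa d^2.$$

The relative interior condition gives $c>0$ with $\mathcal N_{x_\star}\cap B(0,2c)\subset\bar\partial f(x_\star)$. For $d>0$, take $v=2cQ_\star(x-y)/d$ above. Since $\|Q_\star(x-y)\|/d\to1$, we obtain (N1).

Next, let $v\in\bar\partial f(x)$ and $D:=f(y)-f(x)-\langle v,y-x\rangle$. The same inequality, and (2.1) at $x$, give $-\kappa d^2\le D\le\beta(x)d+\kappa d^2$. This is (N2).

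Finally, let $u$ be a unit tangent vector at $y$. For small $t>0$, set $y':=\pi(y+tu)=y+tu+O(t^2)$. By (2.1),
$$f(y')\ge f(y)-D+\langle v,y'-y\rangle-\kappa\|y'-x\|^2.$$
Comparing with (2.3) gives $t\langle v-\nabla_{\mathcal M}f(y),u\rangle\le|D|+O(t^2+d^2)$. Choose $t=\sqrt{|D|+d^2}$, or let $t\to0$ if $d=0$. Then
$$\|P_yv-\nabla_{\mathcal M}f(y)\|=O\big(\sqrt{|D|+d^2}\big),\tag{A.4}$$
which together with (N2) yields (N3). ∎

*Proof of Proposition 4.4.* Apply Theorem 2.3 to the graph of $f$. The projection of the graph onto $\mathbb R^n$ is locally bi-Lipschitz. So the strata project onto finitely many $\mathcal C^2$ manifolds, on each of which $f$ is $\mathcal C^2$. The open ones cover a set of full measure.

Fix one such manifold $\mathcal M$ and $x_\star\in\mathcal M$. For $x\to x_\star$ in an open stratum, $y\to x_\star$ in $\mathcal M$, and $v=\nabla f(x)$, Theorem 2.3 gives
$$\|P_yv-\nabla_{\mathcal M}f(y)\|=O(\|x-y\|),\qquad f(x)+\langle v,y-x\rangle-f(y)=o(\|x-y\|).\tag{A.5}$$
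By limits and convex combinations, (A.5) extends to all $x$ near $x_\star$ and all $v\in\bar\partial f(x)$. It is unchanged when $f$ is replaced by $f_p$, and it implies (N2) and (N3).

For each $\mathcal M$, we exclude two null sets of vectors $p$. The first is the set of critical values of the $\mathcal C^1$ map $(y,\zeta)\mapsto\nabla_{\mathcal M}f(y)+\zeta$ on the $n$-dimensional normal bundle of $\mathcal M$. It is null by Sard's theorem. For other $p$, every critical point of $f_p|_{\mathcal M}$ has a nonsingular Hessian, which at a local minimizer is positive definite.

For the second, recall that the Fréchet subdifferential $\hat\partial f(y)$ consists of the $p$ with $f_p(y+w)\ge f_p(y)-o(\|w\|)$. It is a closed convex subset of $\nabla_{\mathcal M}f(y)+\mathcal N_y$. Its boundary in this affine space is empty or has dimension less than $n-\dim\mathcal M$. The union of these boundaries over $y\in\mathcal M$ is therefore a definable set of dimension less than $n$, and we exclude it.

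Now let $p$ avoid all these sets, and let $x_\star\in\mathcal M$ be a local minimizer of $f_p$. Then $p\in\hat\partial f(x_\star)$, so $\hat\partial f_p(x_\star)\supset\mathcal N_{x_\star}\cap B(0,3c)$ for some $c>0$. By compactness of the unit sphere,
$$f_p(x_\star+\zeta)\ge f_p(x_\star)+2c\|\zeta\|\qquad\text{for small }\zeta\in\mathcal N_{x_\star}.\tag{A.6}$$

Given $x$ near $x_\star$, set $y=\pi(x)$ and $\zeta=x-y$. Join $x_\star$ to $y$ by a $\mathcal C^1$ path $\gamma$ in $\mathcal M$ of length $O(\|y-x_\star\|)$. At almost every $t$, the derivative of $f_p(\gamma(t)+\zeta)-f_p(\gamma(t))$ equals $\langle v-\nabla_{\mathcal M}f_p(\gamma(t)),\gamma'(t)\rangle$ for some $v\in\bar\partial f_p(\gamma(t)+\zeta)$. Integrating and using (A.5),
$$f_p(x)-f_p(y)=f_p(x_\star+\zeta)-f_p(x_\star)+O(\|\zeta\|\,\|y-x_\star\|).$$
Since $\zeta-Q_\star\zeta=O(\|\zeta\|\,\|y-x_\star\|)$, condition (N1) follows from (A.6).

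If $f$ is semialgebraic, so is the smallest modulus $\omega$ satisfying (N2)–(N4). A semialgebraic function that tends to zero at $0^+$ is $O(t^\alpha)$ for some $\alpha>0$, which gives the last claim. ∎
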